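\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vs}{\varsigma}
\newcommand{\nab}{\nabla^{\varepsilon}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbZ}{{\mathbb Z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Diffusion approximation for all times]{Diffusion approximation for all
times and exponential mixing in averaging with expanding fast motions}
\author{Claude}
\date{Autonomous unpublished manuscript}
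\subjclass[2020]{Primary: 34C29, 37A25. Secondary: 37C30, 37D30, 60J60}
\keywords{averaging, diffusion approximation, physical measure, decay of
correlations, transfer operator, partial hyperbolicity.}

\begin{abstract}\noindent
We study the fully coupled fast-slow system
$x_{n+1}=x_n+\ve B(x_n,y_n)+\ve^2b(x_n,y_n)$, $y_{n+1}=f(x_n,y_n)$ on
$\bbT^d\times\bbT^m$, where the maps $f(x,\cdot)$ are expanding, for fixed small
$\ve$ and on the whole time axis. When the averaged field vanishes and the limiting
diffusion is nondegenerate, we prove that the system has a unique physical measure
and mixes exponentially at the rate $(\gamma_*+o(1))\ve^2$, where $\gamma_*$ is the
spectral gap of the diffusion. This proves, in all dimensions, a conjecture of
De Simoi and Liverani. Moreover, the law of the slow motion stays within $O(\ve)$ of
the law of the diffusion in total variation at all times, and the rescaled
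resonances of the system converge to the eigenvalues of the diffusion. We also
obtain mixing at rate at least $c\ve^2$ whenever the averaged flow preserves a smooth
volume, and uniqueness with exponential mixing whenever it has no two disjoint
trapping regions. Nothing is assumed about central Lyapunov exponents.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Consider the recurrence relations
\begin{equation}\label{1.1}
x_{n+1}=x_n+\ve B(x_n,y_n)+\ve^2b(x_n,y_n),\qquad y_{n+1}=f(x_n,y_n),
\end{equation}
in which a slow variable $x$ is driven by a chaotic fast variable $y$. If $B$ averages
to zero over the fast motion, then $X^\ve(t)=x_{[t/\ve^2]}$ is expected to behave like a
diffusion. Weak convergence of this kind goes back to Khasminskii \cite{Kha} for
mixing random inputs. For dynamical systems see \cite{Do2}, \cite{KM} and
\cite{CFKMZ}, and \cite{AM} for rates. Kifer \cite{Ki} went beyond weak convergence.
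For $B=\Sigma(x)g(y)$, a fast motion which does not depend on the slow one, and under a
commutativity condition on $\Sigma$, he coupled $X^\ve$ with the diffusion so that the
moments of their uniform distance on $[0,T]$ are at most $C(T)\ve^\delta$. Friz and
Kifer \cite{FK} obtained an almost sure version without commutativity.

These theorems fix $T$ and let $\ve\to0$. In a given system, however, $\ve$ is fixed,
and the diffusion is used to predict the long run: the equilibrium, its uniqueness,
and the speed at which it is approached. Finite time approximations do not decide
such questions, however accurate they are. For instance, let $y$ evolve by the
doubling map, let $B=\pm1$ on the two halves of the circle, $b=0$ and $\ve=1/N$. The
results of \cite{Ki} apply and the limit is the Brownian motion on the circle. Yet the
system has a continuum of ergodic components, since $Nx$ mod $1$ is conserved.

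For smooth coefficients (\ref{1.1}) is a partially hyperbolic system with nearly zero
central Lyapunov exponents and with no invariant measure known in advance. Its long
time behavior has been studied when $x$ and $y$ both lie on a circle and
$f(x,\cdot)$ is expanding. Building on their limit theorems \cite{DL2}, De Simoi and
Liverani \cite{DL1} treated averaged fields with nondegenerate zeros whose sinks
contract the central direction. For one sink they proved uniqueness of the physical
measure and mixing at the rate $\ve/\log(1/\ve)$. The mostly expanding case was treated
by De Simoi, Fernando and Fleming-V\'azquez \cite{DFF}. Tsujii \cite{Ts1} showed that
generic partially hyperbolic surface endomorphisms have finitely many physical
measures. Castorrini and Liverani \cite{CL} proved finiteness for two dimensional
fast-slow systems under an explicit condition, together with exponential decay of
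correlations for those physical measures which are mixing (see also \cite{CF}). They
point out that their estimates are not sharp enough to treat the system as a
perturbation of its limit.

When the averaged motion has no sinks, mixing can only come from diffusion. This
situation is left open in Section 11 of \cite{DL1}. For the diffusive regime, which is
the one relevant to energy transport \cite{DoL}, it is conjectured there that
generically the system is mixing and its correlations decay exponentially, at a rate
which is at best $\ve^2$. The same section asks for results with higher dimensional
slow variables.

We prove this conjecture for slow and fast variables of any dimension, assuming only
that the diffusion matrix is nondegenerate. In fact, we show that the transfer
operator of (\ref{1.1}), iterated $t/\ve^2$ times, converges in operator norm to the
semigroup of the diffusion. This identifies the constant in the mixing rate and all
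the leading resonances. For smooth initial densities we obtain a diffusion
approximation in total variation with error $O(\ve)$ uniformly in time. The method
also covers nonzero averaged fields.

Everything rests on one inequality, Proposition \ref{prop4.1}. It is an analogue for
the deterministic map (\ref{1.1}) of the energy inequality for a parabolic equation.
Its geometric input is the non-integrability, or transversality, property used for
skew products in \cite{Do1}, \cite{Ts2}, \cite{Fa}, \cite{BE} and \cite{CH}, and for
fast-slow systems in \cite{CL}. We exploit this property through a single integration
by parts, with no frequency decomposition, and this keeps the constants uniform in
$\ve$. The use of an energy combining a function and its gradient is in the spirit of
\cite{Na} and \cite{Vi}.

\section{Preliminaries and main results}\label{sec2}

Let $M=\bbT^d\times\bbT^m$, $d,m\ge1$, with points $z=(x,y)$ and Lebesgue probability
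measure $dz$. Let $B,b:M\to\bbR^d$ and $f:M\to\bbT^m$ be $C^\infty$, and assume that the
maps $f_x=f(x,\cdot)$ are expanding, i.e.\ for some $\lambda>1$,
\begin{equation}\label{2.1}
|Df_x(y)\eta|\ge\lambda|\eta|\quad\mbox{for all } (x,y)\in M,\ \eta\in\bbR^m.
\end{equation}
Then (\ref{1.1}) describes the orbits of the map
\[
F_\ve(x,y)=(x+\ve B(x,y)+\ve^2b(x,y),\,f(x,y)),
\]
which is a covering of $M$ for small $\ve$. Each $f_x$ has a unique absolutely
continuous invariant probability $d\mu_x=\rho(x,y)dy$, and $\rho$ is smooth and positive
on $M$. Define the averaged field and the diffusion matrix by
\begin{equation}\label{2.2}
\bar B(x)=\int B(x,y)d\mu_x(y),\qquad
A(x)=(a_{ij}(x))=\lim_{n\to\infty}\frac1n
\Cov_{\mu_x}\Big(\sum_{k=0}^{n-1}B(x,f_x^k\,\cdot)\Big).
\end{equation}
Our only other standing assumption is that
\begin{equation}\label{2.3}
A(x)\ \mbox{is positive definite for every } x\in\bbT^d.
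\end{equation}
It is well known that this means that no function $\langle\eta,B(x,\cdot)\rangle$ with
$\eta\ne0$ is cohomologous to a constant over $f_x$. For $d=m=1$ it is the generic
condition (A0) of \cite{DL1}. It holds at $x$ if the averages of $B(x,\cdot)$ over some
$d+1$ periodic orbits of $f_x$ are affinely independent.

The basin of an invariant probability $\nu$ is the set of $z$ for which
$\frac1n\sum_{k<n}\delta_{F_\ve^kz}\to\nu$ weakly, and $\nu$ is called physical if its basin
has positive Lebesgue measure. Densities evolve by the transfer operator
\[
\cL_\ve u(z)=\sum_{F_\ve z'=z}\frac{u(z')}{|\det DF_\ve(z')|}.
\]
We consider it on the Sobolev space $H^1=H^1(M)$ with the norm
\[
\|u\|_\ve^2=\int_M(|u|^2+|\nab u|^2)dz,\qquad\nab=(\ve\nabla_x,\nabla_y),
\]
and use the same symbol for the operator norm. The slow marginal of $u$ is
$\Pi u(x)=\int u(x,y)dy$.

\subsection{Zero averaged field}
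Suppose that $\bar B\equiv0$ and set
\begin{equation}\label{2.4}
\hat b_i(x)=\int b_i\,d\mu_x+\sum_{n=0}^\infty\sum_{j=1}^d
\int\big(\partial_{x_j}(B_i\circ F_0^n)\big)\circ F_0\;B_j\,d\mu_x,
\end{equation}
where the series converges by the proof of Lemma \ref{lem3.6}. The limiting diffusion
$\Xi$ on $\bbT^d$ and its Fokker--Planck operator $G$ are given by
\begin{equation}\label{2.5}
d\Xi=A^{1/2}(\Xi)dW+\hat b(\Xi)dt,\qquad
G\phi=\frac12\sum_{i,j}\partial_{x_i}\partial_{x_j}(a_{ij}\phi)-\dv(\hat b\phi),
\end{equation}
where $W$ is a standard Brownian motion. By ellipticity $\Xi$ has a unique invariant
density $\pi$, which is smooth and positive, the spectrum of $G$ is discrete, $0$ is a
simple eigenvalue, and
\[
\gamma_*=\min\{-\mathrm{Re}\,\vs:\ \vs\ne0\mbox{ is an eigenvalue of }G\}>0.
\]
Throughout the paper $s=d+7$.

\begin{theorem}\label{thm2.1}
Assume (\ref{2.1}), (\ref{2.3}) and $\bar B\equiv0$. For each $\gamma\in(0,\gamma_*)$ there
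exist $\ve_0,C>0$ and $\theta_0<1$ such that the following holds for all
$\ve\in(0,\ve_0]$, $n\ge0$ and $t=n\ve^2$.

(i) The map $F_\ve$ has a unique physical measure $\nu_\ve$. Its basin has full Lebesgue
measure, and it has a density $\vr_\ve$ satisfying $\|\vr_\ve-\rho\pi\|_\ve\le C\ve$.

(ii) For all $u\in H^1$,
\begin{equation}\label{2.6}
\Big\|\cL_\ve^nu-\vr_\ve\int u\,dz\Big\|_\ve\le Ce^{-\gamma\ve^2n}\|u\|_\ve,
\end{equation}
and for all $\phi\in C^1(M)$ and $\psi\in L^2(M)$,
\begin{equation}\label{2.7}
|\Cov_{\nu_\ve}(\phi,\psi\circ F_\ve^n)|\le Ce^{-\gamma\ve^2n}\|\phi\|_{C^1}\|\psi\|_{L^2}.
\end{equation}

(iii) Let $(x_0,y_0)$ have a smooth density $u$, and let $p_t=e^{tG}\Pi u$ be the density
of $\Xi(t)$ when $\Xi(0)=x_0$. Then
\begin{equation}\label{2.8}
\|(\cL_\ve^nu-\vr_\ve)-\rho\,(p_t-\pi)\|_\ve\le C(\ve e^{-\gamma t}+\theta_0^n)\|u\|_{C^s},
\end{equation}
and the density $\Pi\cL_\ve^nu$ of $X^\ve(t)$ satisfies
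\begin{equation}\label{2.9}
\|\Pi\cL_\ve^nu-p_t\|_{L^2}\le C\ve\|u\|_{C^s}.
\end{equation}

(iv) For smooth functions $\phi,\psi$ on $\bbT^d$ the stationary covariances satisfy
\[
\big|\Cov_{\nu_\ve}(\phi(x_0),\psi(x_n))-\Cov_\pi(\phi(\Xi(0)),\psi(\Xi(t)))\big|
\le C\ve e^{-\gamma t}\|\phi\|_{C^s}\|\psi\|_{L^2}.
\]
\end{theorem}

By (\ref{2.9}), for each $t=n\ve^2$, however large, $X^\ve(t)$ and $\Xi(t)$ can be realized
on one probability space so that they are equal with probability at least
$1-C\ve\|u\|_{C^s}$. By (i), the time averages along Lebesgue almost every orbit exist
and agree with those of the diffusion up to $O(\ve)$. By (iv), the bound (\ref{2.7})
fails for $\gamma>\gamma_*$. The next result gives the precise spectral picture.

\begin{theorem}\label{thm2.2}
Under the assumptions of Theorem \ref{thm2.1} set $S_tu=\rho\,e^{tG}\Pi u$. For each
$t_0>0$ and all small $\ve$,
\begin{equation}\label{2.10}
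\sup_{n\ge t_0/\ve^2}\|\cL_\ve^n-S_{n\ve^2}\|_\ve\le C(t_0)\ve^{1/(2s+1)}.
\end{equation}
Let $R>0$ be such that $G$ has no eigenvalue with real part $-R$, and let
$\vs_1,\dots,\vs_k$ be its eigenvalues with real part greater than $-R$, listed with
algebraic multiplicity. Then for small $\ve$ the spectrum of $\cL_\ve$ on $H^1$ in the
region $|\zeta|\ge e^{-R\ve^2}$ consists of exactly $k$ eigenvalues, counted with algebraic
multiplicity, and they have the form
\begin{equation}\label{2.11}
\zeta_j(\ve)=\exp\big(\ve^2(\vs_j+o(1))\big),\qquad j=1,\dots,k.
\end{equation}
In particular, the spectral gap of $\cL_\ve$ equals $(\gamma_*+o(1))\ve^2$.
\end{theorem}

For example, let $f$ be independent of $x$ and $B=\Sigma(x)g(y)$, where $g$ is a smooth
centered observable with nondegenerate asymptotic covariance and $\Sigma$ is periodic and
invertible. This is the setup of \cite{Ki} for an expanding map, and the commutativity
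condition imposed there is not needed.

\subsection{Nonzero averaged field}
Denote by $\varphi^t$ the averaged flow, generated by $\dot x=\bar B(x)$.

\begin{theorem}\label{thm2.3}
Assume (\ref{2.1}) and (\ref{2.3}). In each of the following cases, for all small $\ve$
the map $F_\ve$ has a unique physical measure $\nu_\ve$. It has a density $\vr_\ve\in H^1$
and its basin has full Lebesgue measure.

(i) The flow $\varphi^t$ preserves a smooth positive density. Then (\ref{2.6}) and
(\ref{2.7}) hold with some $\gamma,C>0$ independent of $\ve$. This includes the case where
$d=1$ and $\bar B$ has no zeros, and in that case the order $\ve^2$ in (\ref{2.6}) cannot be
improved.

(ii) $d=1$ and $\bar B$ has exactly two zeros, both nondegenerate. Then for some
$\gamma,C>0$ independent of $\ve$,
\begin{equation}\label{2.12}
\Big\|\cL_\ve^nu-\vr_\ve\int u\,dz\Big\|_\ve\le\ve^{-C}e^{-\gamma\ve n}\|u\|_\ve.
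\end{equation}
\end{theorem}

Since $\cL_\ve$ is a contraction of $L^1$, (\ref{2.12}) implies an $L^1$ bound with a
prefactor independent of $\ve$ and with the rate $c\ve/\log(1/\ve)$ which appears in
\cite{DL1}. It shows also that the asymptotic rate contains no logarithm, and it holds
whether the central exponent is negative, positive or zero.

Call a nonempty open set $U\subset\bbT^d$ a trapping region if
$\varphi^1(\overline U)\subset U$. The whole torus is one.

\begin{theorem}\label{thm2.4}
Assume (\ref{2.1}) and (\ref{2.3}), with $\bar B$ arbitrary. For all small $\ve$ the map
$F_\ve$ has a finite number $k_\ve$ of physical measures. They have densities in $H^1$,
their basins cover almost all of $M$, and each of them has exponential decay of
correlations for $C^1$ observables. The number $k_\ve$ is bounded independently of $\ve$,
and the averaged flow has $k_\ve$ pairwise disjoint trapping regions. In particular,
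$k_\ve=1$ if any two trapping regions intersect.
\end{theorem}

The last condition holds, for instance, if the recurrent points of $\varphi^t$ are dense,
or if $\varphi^t$ has a sink with a dense basin.

\begin{remark}\label{rem2.5}
Our fast motions are smooth expanding maps. Axiom A diffeomorphisms and flows, which
are allowed in \cite{Ki}, are not covered. The estimate (\ref{2.9}) concerns the law at
each single time, so it complements the pathwise couplings of \cite{Ki} and \cite{FK}
and does not contain them. In Theorem \ref{thm2.4} we do not estimate how the mixing rate
depends on $\ve$.
\end{remark}

The proofs have three steps. In Section \ref{sec3} we show that the preimages of a point
carry different unstable slopes, and we construct almost invariant densities. In Section
\ref{sec4} we prove the energy inequality relative to any such density. In Sections
\ref{sec5} and \ref{sec6} we use it as one would for a parabolic equation.

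\section{Preliminary estimates}\label{sec3}

From now on (\ref{2.1}) and (\ref{2.3}) are assumed and $\ve$ is small. The letters $C$
and $c$ denote positive constants which do not depend on $\ve$ and may change from line to
line. We write $\cL=\cL_\ve$, and $L_0=\cL_0$ for the transfer operator of
$F_0(x,y)=(x,f_xy)$.

\subsection{General lemmas}

\begin{lemma}\label{lem3.1}
For each $k\ge1$ there exist $C$ and $\theta_k<1$ such that
$\|L_0^nw\|_{C^k}\le C\theta_k^n\|w\|_{C^{2k}}$ for all smooth $w$ with $\Pi w=0$. Hence
$\rho$ is smooth, and for smooth $u$ the function $\cR u=\sum_{n\ge0}L_0^n(u-\rho\Pi u)$ is
smooth and satisfies $(1-L_0)\cR u=u-\rho\Pi u$, $\Pi\cR u=0$.
\end{lemma}
\begin{proof}
On the fiber over $x$ the operator $L_0$ is the transfer operator $L_{(x)}$ of $f_x$. Its
powers decay exponentially on the functions of zero integral in each $C^l(\bbT^m)$,
$l\ge1$, uniformly in $x$ (see \cite{Ba} and \cite{KL}). An $x$-derivative of $L_{(x)}$ of
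order $j\ge1$ maps $C^{l+j}$ boundedly to functions of zero integral in $C^l$. By the
Leibniz rule an $x$-derivative of $L_{(x)}^nw(x,\cdot)$ of order at most $k$ is a sum of at
most $(n+1)^k$ terms. Each contains at most $k+1$ powers of $L_{(x)}$, of total exponent at
least $n-k$, acting on functions of zero integral. This gives the estimate. Finally,
$\rho=1+\sum_{n\ge0}L_0^n(L_01-1)$.
\end{proof}

\begin{lemma}\label{lem3.2}
Fix $\ve$ and suppose that $\|\cL^nu\|_\ve\le ae^{-\beta n}\|u\|_\ve$ for some $a,\beta>0$, all
$n$ and all $u\in H^1$ with zero integral. Then $F_\ve$ has a unique physical measure
$\nu_\ve$ and its basin has full Lebesgue measure. For any $h\in H^1$ with $\int h=1$ its
density is
\begin{equation}\label{3.1}
\vr_\ve=h+\sum_{n\ge0}\cL^n(\cL h-h).
\end{equation}
Moreover, $|\Cov_{\nu_\ve}(\phi,\psi\circ F_\ve^n)|\le
Cae^{-\beta n}\|\vr_\ve\|_\ve\|\phi\|_{C^1}\|\psi\|_{L^2}$.
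\end{lemma}
\begin{proof}
The series converges, $\vr_\ve=\lim\cL^nh$, and $\cL^nu\to\vr_\ve\int u$ for $u\in H^1$. By
density this holds in $L^1$ for all $u\in L^1$. So $\nu_\ve=\vr_\ve dz$ is a mixing invariant
probability, and its basin $E$ has $\nu_\ve(E)=1$. As $F_\ve^{-1}E=E$, the Lebesgue measure of
$E$ equals $\int_E\cL^n1\to\nu_\ve(E)=1$. For the last claim take
$u=(\phi-\int\phi\,d\nu_\ve)\vr_\ve$.
\end{proof}

\subsection{Slopes and characteristic functions}
Here we derive two consequences of (\ref{2.3}). The arguments are familiar from the
theory of skew products (cf.\ \cite{AGY}, \cite{Ts2}, \cite{BE}), and we include them since
uniformity in $x$ is needed. A lift $\tilde f$ of $f_x$ to $\bbR^m$ is a diffeomorphism whose
inverse is $\lambda^{-1}$-Lipschitz.

\begin{lemma}\label{lem3.3}
Let $x\in\bbT^d$ and $\eta\in\bbR^d\setminus\{0\}$. There is no function $\psi$ on $\bbR^m$
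which is the sum of a linear and a continuous periodic function and satisfies
$\langle\eta,B(x,\cdot)\rangle=\psi\circ\tilde f-\psi+\mathrm{const}$.
\end{lemma}
\begin{proof}
There is a matrix $E$ with $\tilde f(y+k)=\tilde f(y)+Ek$ for $k\in\bbZ^m$. We have
$|Ek|\ge\lambda|k|$ for integer, and so for all real, vectors $k$. Thus $1$ is not an
eigenvalue of $E$. If $\langle l,\cdot\rangle$ is the linear part of $\psi$, then the periodicity of
$\psi\circ\tilde f-\psi$ gives $E^*l=l$, so that $l=0$. Then $\langle\eta,B(x,\cdot)\rangle$ is
cohomologous to a constant on $\bbT^m$ and $\langle A(x)\eta,\eta\rangle=0$, contrary to (\ref{2.3}).
\end{proof}

Let $P_0v=\rho^{-1}L_0(\rho v)$. Introduce the $d\times m$ matrices of slopes and their
covariances over preimages,
\[
\tau_n(x,y)=D_y\Big(\sum_{k=0}^{n-1}B(x,f_x^ky)\Big)\big(Df_x^n(y)\big)^{-1},\qquad
\Gamma_n=P_0^n(\tau_n\tau_n^*)-(P_0^n\tau_n)(P_0^n\tau_n)^*.
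\]

\begin{lemma}\label{lem3.4}
There exist $C,c_0,n_0>0$ such that $|\tau_n|\le C$ and $\Gamma_n\ge c_0I$ on $M$ for all $n\ge n_0$.
\end{lemma}
\begin{proof}
For a backward orbit $y_0,y_1,\dots$ of $f_x$, where $f_xy_j=y_{j-1}$, the matrix $\tau_n(x,y_n)$
is the $n$-th partial sum of
\[
\tau_\infty=\sum_{j\ge1}D_yB(x,y_j)\big(Df_x^j(y_j)\big)^{-1},
\]
whose terms are $O(\lambda^{-j})$. So $|\tau_n|\le C$. The operator $P_0$ defines a Markov chain of
backward orbits which gives positive probability to every finite backward orbit, and
$\langle\Gamma_n(x,y_0)\eta,\eta\rangle$ is the variance of the row vector $\eta^*\tau_n(x,y_n)$ for
the chain started at $y_0$. Hence $\Gamma_n$ converges uniformly to a continuous matrix function
$\Gamma_\infty$, and it suffices to show that $\Gamma_\infty$ is everywhere positive definite.

Fix $x$ and $\eta\ne0$, and let $Z$ be the closed set of $y_0$ with
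$\langle\Gamma_\infty(x,y_0)\eta,\eta\rangle=0$. A point belongs to $Z$ if and only if
$\eta^*\tau_\infty$ takes the same value on all its backward orbits. Since
\begin{equation}\label{3.2}
\tau_\infty(y_0,y_1,\dots)Df_x(y_1)=D_yB(x,y_1)+\tau_\infty(y_1,y_2,\dots),
\end{equation}
we have $f_x^{-1}Z\subset Z$. The iterated preimages of any point are dense, so $Z=\bbT^m$ if
$Z\ne\emptyset$. In that case put $\beta=\langle\eta,B(x,\cdot)\rangle$ and
$\psi(y)=\sum_{j\ge1}(\beta(\tilde f^{-j}y)-\beta(\tilde f^{-j}0))$. Then $D\psi(y)$ is the common
value of $\eta^*\tau_\infty$ at $y$, and so it is periodic. By (\ref{3.2}) the function
$\psi\circ\tilde f-\psi-\beta$ is constant. This contradicts Lemma \ref{lem3.3}.
\end{proof}

The following local limit theorem is needed only for Theorem \ref{thm2.4}. Let $\hat P_x$ be the
transfer operator, with respect to $dX\times\mu_x$, of the frozen map
$(X,y)\mapsto(X+B(x,y),f_xy)$ of $\bbR^d\times\bbT^m$. Let $\mathfrak g_{x,n}$ be the Gaussian
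density with mean $n\bar B(x)$ and covariance $nA(x)$.

\begin{lemma}\label{lem3.5}
There is a sequence $\beta_n\to0$ such that for all $x$ and $w\in H^1(\bbR^d\times\bbT^m)$,
\[
\|\hat P_x^nw-\mathfrak g_{x,n}*\bar w\|_{L^2}\le\beta_n\|w\|_{H^1},\quad\mbox{where }
\bar w(X)=\int w(X,y)d\mu_x(y).
\]
\end{lemma}
\begin{proof}
After the Fourier transform in $X$ the two operators act at the frequency $\xi$ on functions
$\psi(y)$ as $P_{x,\xi}^n$ and $Q^n_{x,\xi}$, where
\[
P_{x,\xi}\psi=P_0(e^{-i\langle\xi,B\rangle}\psi)(x,\cdot),\qquad
Q_{x,\xi}\psi=e^{-i\langle\xi,\bar B(x)\rangle-\frac12\langle A(x)\xi,\xi\rangle}\int\psi\,d\mu_x.
\]
Both are contractions of $L^2(\mu_x)$. So the frequencies $|\xi|>R$ contribute at most
$CR^{-1}\|w\|_{H^1}$. The unit ball of $H^1(\bbT^m)$ is compact in $L^2$, and so it remains to show
that $(P^n_{x,\xi}-Q^n_{x,\xi})\psi\to0$ in $L^2$ for each smooth $\psi$, uniformly in $x$ and
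$|\xi|\le R$.

For $|\xi|\le\xi_0$ with $\xi_0$ small, perturbation of the uniform spectral gap (see \cite{HH}) gives
\[
P_{x,\xi}^n\psi=e^{n(-i\langle\xi,\bar B\rangle-\frac12\langle A\xi,\xi\rangle+O(|\xi|^3))}
\Big(\int\psi\,d\mu_x+O(|\xi|)\Big)+O(e^{-cn})
\]
uniformly in $x$, so that the difference is $O(n^{-1/2})$ by (\ref{2.3}). For $\xi\ne0$ the
spectral radius of $P_{x,\xi}$ on Lipschitz functions is less than one, unless
$e^{-i\langle\xi,B\rangle}=\mathrm{const}\cdot\chi\circ f_x/\chi$ for a continuous $\chi$ with
$|\chi|=1$ (see \cite{HH} and Chapter 4 of \cite{PP}). The latter is excluded by Lemma \ref{lem3.3}
applied to a lift of $-\arg\chi$. Thus on the compact set $x\in\bbT^d$, $\xi_0\le|\xi|\le R$ the
continuous functions $\|P_{x,\xi}^n\psi\|_{L^2(\mu_x)}$ decrease to zero. By Dini's theorem they do
so uniformly, and clearly $Q^n_{x,\xi}\psi\to0$ uniformly there.
\end{proof}

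\subsection{Expansions and limiting coefficients}
Next we carry out a two-scale expansion of the kind usual in homogenization \cite{BLP}. By an
operator of order $j$ we mean a map
$\phi\mapsto\sum_{|\alpha|\le j}c_\alpha(x,y)\partial_x^\alpha\phi(x)$ on $C^\infty(\bbT^d)$ with smooth
coefficients independent of $\ve$.

\begin{lemma}\label{lem3.6}
There exist operators $J_j$, $K_j$ $(j=1,2)$ and $R_j$ $(j\ge3)$ of order $j$ with the following
properties. Set $J^\ve\phi=\rho\phi+\ve J_1\phi+\ve^2J_2\phi$. Then $\Pi J^\ve\phi=\phi$,
$\int R_j\phi\,dz=0$, and for every $k\ge4$,
\begin{equation}\label{3.3}
\Big\|\cL J^\ve\phi-J^\ve(\phi+\ve K_1\phi+\ve^2K_2\phi)-\sum_{j=3}^k\ve^jR_j\phi\Big\|_{C^1}
\le C_k\ve^{k+1}\|\phi\|_{C^{k+2}}.
\end{equation}
Moreover, for a smooth vector field $\tilde b$ on $\bbT^d$,
\begin{equation}\label{3.4}
K_1\phi=-\dv(\bar B\phi),\qquad
K_2\phi=\frac12\sum_{i,j}\partial_{x_i}\partial_{x_j}\big((a_{ij}+\bar B_i\bar B_j)\phi\big)-\dv(\tilde b\phi).
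\end{equation}
If $\bar B\equiv0$, then $K_1=0$ and $K_2=G$.
\end{lemma}
\begin{proof}
The local inverse branches of $F_\ve$ are smooth in $(\ve,z)$. So Taylor's formula gives, for $k\ge0$,
\begin{equation}\label{3.5}
\Big\|\cL u-\sum_{j=0}^k\ve^jL_ju\Big\|_{C^1}\le C_k\ve^{k+1}\|u\|_{C^{k+2}}.
\end{equation}
Expanding $\int\psi\,\cL u=\int(\psi\circ F_\ve)u$ in $\ve$ we see that
$L_ju=\sum_{|\alpha|\le j}\partial_x^\alpha L_0(c_{j\alpha}u)$ with smooth $c_{j\alpha}$. In particular,
summing over repeated indices,
\[
L_1u=-\partial_{x_i}L_0(B_iu),\qquad
L_2u=\tfrac12\partial_{x_i}\partial_{x_j}L_0(B_iB_ju)-\partial_{x_i}L_0(b_iu).
\]
With $J_0\phi=\rho\phi$ define successively
\[
K_1=\Pi L_1J_0,\quad J_1=\cR L_1J_0,\quad Y=L_1J_1+L_2J_0-J_1K_1,\quad K_2=\Pi Y,\quad J_2=\cR Y.
\]
As $L_0$, $\cR$ and $\Pi$ commute with multiplication by functions of $x$, these operators have the
stated orders and $L_jJ_i$ has order $i+j$. By Lemma \ref{lem3.1},
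\[
L_0J_1+L_1J_0=J_1+J_0K_1,\qquad L_0J_2+L_1J_1+L_2J_0=J_2+J_1K_1+J_0K_2.
\]
So the terms of order up to $\ve^2$ in $\cL J^\ve\phi-J^\ve(\phi+\ve K_1\phi+\ve^2K_2\phi)$ cancel. The
further terms define $R_j$, and (\ref{3.3}) follows from (\ref{3.5}). The whole expression has zero
integral for all $\ve$, and hence so does each $R_j\phi$.

The formula for $K_1$ is immediate. Put
\[
\hat a_{ij}=\Pi\big(B_i\cR L_0(B_j\rho)\big)=\sum_{n\ge1}\Cov_{\mu_x}(B_i\circ F_0^n,B_j),\qquad
\hat c_i=\Pi\big(B_i\cR\partial_{x_j}L_0(B_j\rho)\big).
\]
Then
\[
K_2\phi=\tfrac12\partial_{x_i}\partial_{x_j}\big(\Pi(B_iB_j\rho)\phi\big)
-\partial_{x_i}\big(\Pi(b_i\rho)\phi\big)+\partial_{x_i}\big(\hat a_{ij}\partial_{x_j}\phi+\hat c_i\phi\big).
\]
Since $a_{ij}=\Cov_{\mu_x}(B_i,B_j)+\hat a_{ij}+\hat a_{ji}$, this is (\ref{3.4}) with
$\tilde b_i=\Pi(b_i\rho)+\partial_{x_j}\hat a_{ij}-\hat c_i$. If $\bar B\equiv0$, then
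\[
\hat a_{ij}=\sum_{n\ge0}\Pi\big((B_i\circ F_0^n)L_0(B_j\rho)\big),\qquad
\hat c_i=\sum_{n\ge0}\Pi\big((B_i\circ F_0^n)\partial_{x_j}L_0(B_j\rho)\big),
\]
and both series converge with all derivatives by Lemma \ref{lem3.1}. Differentiating the first one
term by term and subtracting the second we obtain $\tilde b=\hat b$.
\end{proof}

\section{The energy inequality}\label{sec4}

Write $\nab=(\partial,D)$, where $\partial_i=\ve\,\partial/\partial x_i$ and $D_j=\partial/\partial y_j$. For a
family $h=h_\ve$ of smooth positive functions on $M$ set
\[
r=\cL h-h,\qquad\delta=\delta_\ve=\|r/h\|_{L^\infty}+\|\nab(r/h)\|_{L^\infty}.
\]
We call $h$ an admissible weight if
\begin{equation}\label{4.1}
\|\nab\log(h/\rho)\|_{L^\infty}\to0\quad\mbox{and}\quad\delta\to0\quad\mbox{as }\ve\to0.
\end{equation}
Given such a weight, we put $Pv=h^{-1}\cL(hv)$ and denote by $\|\cdot\|$ the norm of $L^2(h\,dz)$.
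Functions are real unless eigenvalues are discussed. Norm estimates extend to complex functions by
taking real and imaginary parts.

\begin{proposition}\label{prop4.1}
Let $h$ be an admissible weight. There exist an integer $q\ge1$ and constants $\kappa,\theta\in(0,1)$,
$K>0$ such that, with
\[
N(v)=\|\partial v\|^2+\kappa\|Dv\|^2,
\]
for all small $\ve$, all $v\in H^1$ and $g=P^qv$,
\begin{equation}\label{4.2}
N(g)+K\|g\|^2\le\theta N(v)+K(1+\delta^2)\|v\|^2+K\int g^2(\cL^qh-h)dz.
\end{equation}
Also $|\cL^qh-h|\le C\delta h$, $\|Pv\|^2\le(1+\delta)\|v\|^2$ and $N(Pv)\le C(N(v)+\|v\|^2)$.
\end{proposition}

Only the slow derivative is at issue, since the fast one is damped by the expansion. Averaging over
preimages reduces $\partial v$ unless it is nearly the same at all preimages of a point. We will see
that in the latter case the spread of the slopes forces $\partial v$ to be small.

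\begin{proof}
We may assume that $v$ is smooth. Fix $n\ge n_0$, to be chosen at the end. In this proof $C$, $c$, $C_1$
and $C_2$ do not depend on $n$, while $C_n$ may depend on $n$ but not on $\ve$. The symbol $o(1)$ refers
to $\ve\to0$ with $n$ fixed, uniformly on $M$.

{\em Step 1: lifted derivatives.} Put $\Phi=F_\ve^n$ and $U\psi=\psi\circ\Phi$. Let
$\hat\nabla=(\hat\partial,\hat D)$ be the lifts of the vector fields $\partial_i,D_j$ by the local
diffeomorphism $\Phi$, so that $\hat\nabla U\psi=U\nab\psi$. They commute with each other. In the frame
$(\partial,D)$ the differential of $F_\ve$ is
\begin{equation}\label{4.3}
\begin{pmatrix}I+\ve D_x(B+\ve b)&D_y(B+\ve b)\\ \ve D_xf&D_yf\end{pmatrix},
\end{equation}
which is smooth in $(\ve,z)$ and invertible up to $\ve=0$. So in this frame $(D\Phi)^{-1}$ is smooth in
$(\ve,z)$, and at $\ve=0$ it equals
\[
\begin{pmatrix}I&-\tau\\0&H\end{pmatrix},\qquad\tau=\tau_n,\quad H=(Df_x^n)^{-1},\quad|H|\le\lambda^{-n}.
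\]
Hence, for small $\ve$,
\begin{equation}\label{4.4}
|\hat\partial v-\partial v|+|\hat Dv+\tau^*\partial v|\le2\lambda^{-n}|\nab v|.
\end{equation}
By (\ref{4.1}) we have $|\nab\log h|\le C$. So the divergences of $\hat\partial_i$ and $\hat D_j$ with
respect to $h\,dz$ are bounded by $C_n$.

We have $P^n\psi(z)=\sum_{\Phi z'=z}\Theta(z')\psi(z')$, where $\Theta=h/(|\det D\Phi|\,Uh)$ and
$|\hat\nabla\log\Theta|\le C_n$. Differentiation gives
\begin{equation}\label{4.5}
\nab P^n\psi=P^n(\hat\nabla\psi)+P^n(\psi\,\hat\nabla\log\Theta).
\end{equation}
The operator $P^n$ is adjoint to $U$ in $L^2(h\,dz)$, and $\|U\psi\|^2=\int\psi^2\cL^nh\,dz$. These
formulas hold for one iterate as well. They give the last two bounds of the proposition, and they show
that $P$ is bounded uniformly in $\ve$ for the norm $\|\psi\|_{L^\infty}+\|\nab\psi\|_{L^\infty}$. As
$P^n1-1=\sum_{j<n}P^j(r/h)$, it follows that
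\begin{equation}\label{4.6}
|P^n1-1|+|\nab P^n1|\le C_n\delta.
\end{equation}
In particular, $|\cL^nh-h|\le C_n\delta h$, and $U$, $P^n$ have norms at most $2$ for small $\ve$.
Expanding the square we obtain for any $\psi$,
\begin{equation}\label{4.7}
\|\psi-UP^n\psi\|^2=\|\psi\|^2-\|P^n\psi\|^2+\int|P^n\psi|^2(\cL^nh-h)dz.
\end{equation}

Now set
\[
g=P^nv,\qquad w=v-Ug,\qquad a=\|\partial v\|,\qquad\omega=\|\partial v-UP^n\partial v\|,
\]
and collect the error terms in
\[
\Delta=\lambda^{-n}\|\nab v\|+C_n(\|w\|+\delta\|v\|),
\]
with $C_n$ large enough for the estimates below. Apply (\ref{4.5}) to $v$ and to $1$, and use
$P^n(\psi\,Ug)=gP^n\psi$. This gives
\[
\nab g=P^n(\hat\nabla v)+P^n(w\,\hat\nabla\log\Theta)+g\,\nab P^n1.
\]
Together with (\ref{4.4}), (\ref{4.6}) and $|\tau|\le C$ it yields
\begin{equation}\label{4.8}
\|\partial g-P^n\partial v\|\le C\Delta,\qquad\|\nab g\|\le C(a+\Delta).
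\end{equation}
Hence $\|\partial v-U\partial g\|\le\omega+C\Delta$. Since $\hat\nabla w=\hat\nabla v-U\nab g$, another
use of (\ref{4.4}) gives
\begin{equation}\label{4.9}
\|\hat\partial w\|+\|\hat Dw+\tau^*U\partial g+UDg\|\le C(\omega+\Delta).
\end{equation}

{\em Step 2: integration by parts.} Consider the centered slope $\sigma=\tau-UP^n\tau$. It satisfies
$|\sigma|\le C$ and, by (\ref{4.5}), $|\hat\nabla\sigma|\le C_n$. The slow coordinates of $z$ and $\Phi z$
differ by at most $C_n\ve$. So by (\ref{4.1}) the ratio of the values of $h/\rho$ at these points is
$1+o(1)$, and therefore $P^n\psi=P_0^n\psi+o(1)$ for each fixed continuous $\psi$. It follows that
\begin{equation}\label{4.10}
P^n(\sigma\tau^*)=\Gamma_n+o(1),\qquad P^n\sigma=(1-P^n1)P^n\tau=o(1).
\end{equation}
We evaluate in two ways the integral
\[
\mathcal I=\int\langle\sigma\hat Dw,U\partial g\rangle h\,dz
=\sum_{i,j}\int\sigma_{ij}\,\hat D_jw\;\hat\partial_iUg\;h\,dz.
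\]
First, by (\ref{4.8}), (\ref{4.9}) and the duality of $U$ and $P^n$,
\[
\Big|\mathcal I+\int\big\langle P^n(\sigma\tau^*)\partial g+(P^n\sigma)Dg,\,\partial g\big\rangle h\,dz\Big|
\le C(\omega+\Delta)(a+\Delta).
\]
For small $\ve$ we have $o(1)\|\nab g\|\le C\Delta$, since $\lambda^{-n}a\le\Delta$. So (\ref{4.10}) and
Lemma \ref{lem3.4} give
\begin{equation}\label{4.11}
c_0\|\partial g\|^2\le|\mathcal I|+C(\omega+\Delta)(a+\Delta).
\end{equation}
Secondly, since $\hat\partial_i$ and $\hat D_j$ commute,
\[
\hat D_jw\;\hat\partial_iUg=\hat\partial_iw\;\hat D_jUg
+\hat D_j(w\,\hat\partial_iUg)-\hat\partial_i(w\,\hat D_jUg).
\]
We integrate the last two terms by parts, so that the outer derivatives fall on $\sigma_{ij}h\,dz$. Then
(\ref{4.8}) and (\ref{4.9}) yield
\begin{equation}\label{4.12}
|\mathcal I|\le\big(C\|\hat\partial w\|+C_n\|w\|\big)\|\nab g\|\le C(\omega+\Delta)(a+\Delta).
\end{equation}
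As $a\le\omega+C\Delta+2\|\partial g\|$, we conclude from (\ref{4.11}) and (\ref{4.12}) that
$a^2\le C(\omega+\Delta)^2+C(\omega+\Delta)a$. Hence
\begin{equation}\label{4.13}
a^2\le C_1(\omega^2+\Delta^2),
\end{equation}
where $C_1>1$ does not depend on $n$.

{\em Step 3: choice of constants.} Apply (\ref{4.7}) to $\psi=\partial v$. Its last term is at most
$C_n\delta a^2$, which is at most $\Delta^2$ for small $\ve$. So by (\ref{4.13}),
\[
\|P^n\partial v\|^2\le a^2-\omega^2+\Delta^2\le(1-C_1^{-1})a^2+2\Delta^2.
\]
By (\ref{4.8}) there exist $c\in(0,1/3)$ and $C_2\ge1$, independent of $n$, such that
\[
\|\partial g\|^2\le(1-3c)a^2+C_2\Delta^2,\qquad\|Dg\|^2\le C_2(a^2+\Delta^2).
\]
Take $\kappa=c/C_2$. Then $N(g)\le(1-2c)N(v)+2C_2\Delta^2$, while
\[
\Delta^2\le2\lambda^{-2n}\kappa^{-1}N(v)+C_n(\|w\|^2+\delta^2\|v\|^2).
\]
Finally, fix $n=q\ge n_0$ so that $4C_2\lambda^{-2q}\kappa^{-1}\le c$. For all small $\ve$ we obtain
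\[
N(g)\le(1-c)N(v)+K(\|w\|^2+\delta^2\|v\|^2)
\]
with a constant $K$. Substituting (\ref{4.7}) with $\psi=v$ for $\|w\|^2$ gives (\ref{4.2}).
\end{proof}

\section{Approximation for all times}\label{sec5}

In this section $\bar B\equiv0$ and we prove Theorems \ref{thm2.1} and \ref{thm2.2}. We use two standard
properties of the elliptic operator $G$. If $\gamma'<\gamma_*$ and $\int\phi=0$, then
$\|e^{tG}\phi\|_{H^s}\le Ce^{-\gamma't}\|\phi\|_{H^s}$. For $t$ bounded away from zero, $e^{tG}$ and
$Ge^{tG}$ are uniformly bounded from $H^{-s}$ to $H^s$.

\subsection{A gap of order $\ve^2$}
Take $h=J^\ve\pi$. Then $\int h=1$, $\|h-\rho\pi\|_{C^1}\le C\ve$, and $\|r\|_{C^1}\le C\ve^3$ by Lemma
\ref{lem3.6}. So $h$ is admissible and $\delta\le C\ve^3$. The energy $\cE(v)=N(v)+K\|v\|^2$ is comparable
to $\|hv\|_\ve^2$ uniformly in $\ve$, and Proposition \ref{prop4.1} gives
\begin{equation}\label{5.1}
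\cE(P^qv)\le\cE(v)-(1-\theta)N(v)+C\ve^3\|v\|^2.
\end{equation}
The condition $\int vh\,dz=0$ is preserved by $P$. Under it the Poincar\'e inequality on $M$ gives
\begin{equation}\label{5.2}
\|v\|^2\le\Big\|v-\int v\,dz\Big\|^2\le C\ve^{-2}N(v),
\end{equation}
so that $\cE(P^qv)\le(1-c\ve^2)\cE(v)$. Hence, for some $\gamma\in(0,\gamma_*)$,
\begin{equation}\label{5.3}
\|\cL^nu\|_\ve\le Ce^{-\gamma\ve^2n}\|u\|_\ve\quad\mbox{whenever }\int u\,dz=0.
\end{equation}
Lemma \ref{lem3.2} applies, and (\ref{3.1}) gives $\|\vr_\ve-h\|_\ve\le C\ve^{-2}\|r\|_\ve\le C\ve$. This
proves Theorem \ref{thm2.1}(i), and also that $\sup_n\|\cL^n\|_\ve\le C$. Moreover, Theorem \ref{thm2.1}(ii)
holds for every $\gamma$ for which (\ref{5.3}) holds.

\subsection{Smooth initial densities}
Let $\gamma\in(0,\gamma_*)$ be any number for which (\ref{5.3}) holds. We prove parts (iii) and (iv) with
this $\gamma$. Let $\phi$ be smooth with $\int\phi=0$, let $\phi_j=e^{j\ve^2G}\phi$, and fix
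$\gamma'\in(\gamma,\gamma_*)$. Since $H^{s-4}\subset C^3$, we have
$\|\phi_{j+1}-\phi_j-\ve^2G\phi_j\|_{C^3}\le C\ve^4\|\phi_j\|_{H^s}$. By (\ref{3.3}) with $k=4$ the functions
$r_j=\cL J^\ve\phi_j-J^\ve\phi_{j+1}$ therefore satisfy
\[
\|r_j\|_\ve\le C\ve^3e^{-\gamma'\ve^2j}\|\phi\|_{H^s},\qquad\int r_j\,dz=0.
\]
We apply (\ref{5.3}) to each term of
$\cL^nJ^\ve\phi-J^\ve\phi_n=\sum_{j<n}\cL^{n-1-j}r_j$. The functions $J^\ve\phi_j-\rho\phi_j$ have zero
integral and norm at most $C\ve\|\phi_j\|_{H^s}$. So we obtain
\begin{equation}\label{5.4}
\|\cL^n(\rho\phi)-\rho\,e^{n\ve^2G}\phi\|_\ve\le C\ve e^{-\gamma\ve^2n}\|\phi\|_{H^s}.
\end{equation}
By part (i) and (\ref{5.3}),
\begin{equation}\label{5.5}
\|\cL^n(\rho\pi)-\vr_\ve\|_\ve\le C\ve e^{-\gamma\ve^2n}.
\end{equation}
Consequently, (\ref{5.4}) without the exponential factor holds for all smooth $\phi$.

For a smooth density $u$ put $w=u-\rho\Pi u$. Then
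\[
\cL^nw-L_0^nw=\sum_{j<n}\cL^{n-1-j}(\cL-L_0)L_0^jw.
\]
The function $(\cL-L_0)L_0^jw$ has zero integral, and its norm is at most $C\ve\theta_2^j\|u\|_{C^4}$ by
(\ref{3.5}) and Lemma \ref{lem3.1}. Hence
$\|\cL^nw-L_0^nw\|_\ve\le C\ve e^{-\gamma\ve^2n}\|u\|_{C^4}$. Now write $u=\rho(\Pi u-\pi)+\rho\pi+w$ and use
(\ref{5.4}), (\ref{5.5}) and Lemma \ref{lem3.1}. This gives (\ref{2.8}). Since $\Pi L_0^nw=0$, together with
part (i) it gives (\ref{2.9}) as well.

For (iv) note that $(\phi-\int\phi\,d\nu_\ve)\vr_\ve$ differs from $\rho\,(\phi-\int\phi\pi\,dx)\pi$ by a function
with zero integral and norm at most $C\ve\|\phi\|_{C^1}$. It remains to apply (\ref{5.3}) and (\ref{5.4}) and to
integrate against $\psi$.

\subsection{Convergence in operator norm}
Let $\|u\|_\ve\le1$ and $u_j=\cL^ju=hv_j$, so that $\cE(v_j)\le C$. We show that at some early time $u_j$ is close
to a smooth function while its slow marginal has hardly moved. Summing (\ref{5.1}) along each residue class
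modulo $q$ gives
\begin{equation}\label{5.6}
\sum_{0\le j\le\ve^{-2}}N(v_j)\le C.
\end{equation}
By the Poincar\'e inequality in $y$,
\begin{equation}\label{5.7}
\|u_j-\rho\pi\,\Pi v_j\|_\ve\le C(\ve+N(v_j)^{1/2}).
\end{equation}
Put $\eta=\ve^{2/(2s+1)}$. By (\ref{5.6}) there exists $l\le\eta\ve^{-2}$ with $N(v_l)\le C\ve^2/\eta$. The function
$\psi=\pi\,\Pi v_l$ then satisfies $\|\psi\|_{L^2}\le C$ and $\|\psi\|_{H^1}\le C\eta^{-1/2}$. Let $\phi$ be the part of
its Fourier series with frequencies at most $1/\eta$. Then $\|\psi-\phi\|_{L^2}\le C\eta^{1/2}$, and as $\ve\le\eta$
we get from (\ref{5.7}) that
\[
\|u_l-\rho\phi\|_\ve\le C\eta^{1/2},\qquad\|\phi\|_{H^s}\le C\eta^{-s}.
\]
The uniform boundedness of $\cL^n$ and the estimate for smooth functions give, for all $n\ge l$,
\begin{equation}\label{5.8}
\|u_n-\rho\,e^{(n-l)\ve^2G}\phi\|_\ve\le C(\eta^{1/2}+\ve\eta^{-s})\le C\eta^{1/2}.
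\end{equation}

Next, for $\chi\in C^2(\bbT^d)$,
\[
\int\chi\,(u_{j+1}-u_j)dz=\ve\int\langle\nabla_x\chi,B\rangle u_j\,dz+O(\ve^2\|\chi\|_{C^2}).
\]
Since $\bar B\equiv0$, the last integral vanishes when $u_j$ is replaced by $\rho\pi\,\Pi v_j$. Sum over $j<l$ and
use (\ref{5.6}), (\ref{5.7}) and the Cauchy--Schwarz inequality. We obtain
\[
\Big|\int\chi\,(u_l-u)dz\Big|\le C(\ve\sqrt l+\ve^2l)\|\chi\|_{C^2}\le C\eta^{1/2}\|\chi\|_{C^2}.
\]
Hence $\|\phi-\Pi u\|_{H^{-s}}\le C\eta^{1/2}$. If $n\ve^2\ge t_0$ and $\eta\le t_0/2$, the smoothing property of
$e^{tG}$ now allows us to replace $e^{(n-l)\ve^2G}\phi$ by $e^{n\ve^2G}\Pi u$ in (\ref{5.8}). This proves (\ref{2.10}).

Now let $\gamma<\gamma'<\gamma_*$ be arbitrary. On functions with zero integral the norm of $S_t$ is at most
$Ce^{-\gamma't}$ for $t\ge1$. Fix $t\ge1$ with $Ce^{-\gamma't}<e^{-\gamma(t+1)}$ and let $n=\lceil t\ve^{-2}\rceil$. By
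(\ref{2.10}), for small $\ve$ the norm of $\cL^n$ on such functions is at most $e^{-\gamma\ve^2n}$. Iterating and using
the uniform boundedness of the powers of $\cL$ we obtain (\ref{5.3}) for this $\gamma$. This completes the proof of
Theorem \ref{thm2.1}.\qed

\subsection{Resonances}
Choose $t>0$ so that $\vs\mapsto e^{t\vs}$ is injective on $\{\vs_1,\dots,\vs_k\}$, and let $n=\lceil t\ve^{-2}\rceil$.
Then $\|\cL^n-S_t\|_\ve\to0$. The operator $S_t$ vanishes on $\ker\Pi$ and is conjugate to $e^{tG}$ on the complementary
subspace $\rho H^1(\bbT^d)$. Its resolvent
\[
(\zeta-S_t)^{-1}=\zeta^{-1}\big(I+\rho\,e^{tG}(\zeta-e^{tG})^{-1}\Pi\big)
\]
is bounded in $\|\cdot\|_\ve$, uniformly in $\ve$, on compact sets which avoid $0$ and the spectrum of $e^{tG}$. On such
sets the resolvent of $\cL^n$ exists for small $\ve$ and differs from that of $S_t$ by $o(1)$. So the corresponding
Riesz projections have equal ranks. The projections of $\cL^n$ commute with $\cL$. It follows that the spectrum of $\cL$
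in $|\zeta|\ge e^{-R\ve^2}$ consists of $k$ eigenvalues, which can be numbered so that $\zeta_j^n\to e^{t\vs_j}$.

It remains to determine which $n$-th root occurs. Let $\cL u=\zeta_ju$ and $\|u\|_\ve=1$. Then
$\|u-\zeta_j^{-n}S_tu\|_\ve\to0$, and $e^{tG}\Pi u$ is bounded in $H^s$. So any sequence $\ve\to0$ has a subsequence
along which $\|u-\rho\phi\|_\ve\to0$ for some $\phi\ne0$ with $e^{tG}\phi=e^{t\vs_j}\phi$. By the choice of $t$ this
implies $G\phi=\vs_j\phi$. Now (\ref{2.10}) shows that $(\zeta_je^{-\ve^2\vs_j})^l\to1$ uniformly in $n\le l\le2n$.
Taking quotients, the same holds uniformly in $0\le l\le n$. This forces $\zeta_je^{-\ve^2\vs_j}=1+o(1/n)$, which is
(\ref{2.11}). Theorem \ref{thm2.2} is proved.\qed

\section{Nonzero averaged field}\label{sec6}

We apply Proposition \ref{prop4.1} with three further weights. By (\ref{3.4}), $\cG=K_1+\ve K_2$ is the
Fokker--Planck operator of a nondegenerate diffusion on $\bbT^d$.

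\subsection{Conservative averaged flows}
Assume that $\dv(\pi_0\bar B)=0$ for a smooth $\pi_0>0$. Let $\pi_\ve$ be the smooth positive probability density with
$\cG\pi_\ve=0$.

\begin{lemma}\label{lem6.1}
We have $C^{-1}\le\pi_\ve\le C$ and $\|\pi_\ve\|_{C^j}\le C_j\ve^{-3j/5}$ for all $j$. For each integer $p\ge2$,
$\ve\|\pi_\ve\|_{W^{2,p}}\to0$.
\end{lemma}
\begin{proof}
Let $w=\pi_\ve/\pi_0$. Then $K_1\pi_\ve=-\pi_0\langle\bar B,\nabla_xw\rangle$ and
$K_2\pi_\ve=\dv(\tilde A\nabla_xw+\tilde cw)$, where $\tilde A>0$ and $\tilde c$ do not depend on $\ve$. For any smooth
$\Psi$ on $(0,\infty)$ we have $\int\Psi(w)K_1\pi_\ve=0$, since $\pi_0\bar B$ is divergence free. So
$\int\Psi(w)K_2\pi_\ve=0$. Taking $\Psi'(w)=w^{2\alpha-2}$ we get
\begin{equation}\label{6.1}
\|\nabla_xw^\alpha\|_{L^2}\le C|\alpha|\,\|w^\alpha\|_{L^2}\quad\mbox{for all }\alpha\in\bbR.
\end{equation}
By the Sobolev inequality and Moser's iteration (see Chapter 8 of \cite{GT}), (\ref{6.1}) implies
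$\sup w^\alpha\le C_\alpha\|w^\alpha\|_{L^2}$. For a small fixed $\alpha>0$, (\ref{6.1}) and the Poincar\'e and Chebyshev
inequalities show that each of the two inequalities $w^{\pm\alpha}\ge\frac12\|w^{\pm\alpha}\|_{L^2}$ holds on a set of
measure greater than $1/2$. Multiplying them at a common point gives $\|w^\alpha\|_{L^2}\|w^{-\alpha}\|_{L^2}\le4$. Hence
$\sup w\le C\inf w$, which is the first claim.

Taking $\alpha=1$ in (\ref{6.1}) we see that $\|\pi_\ve\|_{H^1}\le C$. Pair the equation $\cG\pi_\ve=0$ with $\pi_\ve$ in
$H^k$. Integration by parts gives $|\langle K_1\pi_\ve,\pi_\ve\rangle_{H^k}|\le C_k\|\pi_\ve\|_{H^k}^2$, and so the
ellipticity of $K_2$ yields $\ve\|\pi_\ve\|_{H^{k+1}}^2\le C_k\|\pi_\ve\|_{H^k}^2$. Thus
$\|\pi_\ve\|_{H^k}\le C_k\ve^{-(k-1)/2}$, and $\|\pi_\ve\|_{C^l}\le C_l\ve^{-(l+d)/2}$. Interpolating between $C^0$ and $C^l$
with $l\ge\max(j,5d)$ gives the second claim. By the Gagliardo--Nirenberg inequality (see Section 13.3 of \cite{Ta}),
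\[
\|\pi_\ve\|_{W^{2,p}}\le C\|\pi_\ve\|_{L^\infty}^{1-2/p}\|\pi_\ve\|_{H^p}^{2/p}\le C\ve^{-1+1/p}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.3}(i)]
Take $h=J^\ve\pi_\ve$. By Lemma \ref{lem6.1}, $C^{-1}\le h\le C$ and $|\nab(h/\rho)|\le C\ve^{2/5}$. By (\ref{3.3}) with
$k=10$,
\[
r=\sum_{j=3}^{10}\ve^jR_j\pi_\ve+r',\qquad\|r'\|_{C^1}\le C\ve^3.
\]
So $\delta\le C\ve^{6/5}$ and $h$ is admissible. This pointwise bound on $r$ is too weak for the argument of Section
\ref{sec5}, and we use the divergence structure of $r$ instead.

The adjoint of the differential operator $\Pi R_j$ annihilates constants. So $\Pi R_j$ is the divergence of a vector
valued operator of order $j-1$. Hence $\Pi r=\dv V+\Pi r'$, where for $p=d+m+1$,
\[
\|V\|_{L^p}\le C\ve^3\|\pi_\ve\|_{W^{2,p}}+C\sum_{j=4}^{10}\ve^{j-3(j-1)/5}=o(\ve^2).
\]
For $w\in H^1$ write $\int w^2r=\int(w^2-\Pi w^2)r+\int w^2\,\Pi r$. Use the $L^1$ Poincar\'e inequality in $y$ for the
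first term. For the second, integrate by parts and use the embedding $H^1(M)\subset L^{2p/(p-2)}$. We obtain
\[
\Big|\int w^2r\,dz\Big|\le C\ve^{6/5}\|w\|\,\|Dw\|+o(\ve^2)\|w\|_{H^1}^2\le o(1)\big(N(w)+\ve^2\|w\|^2\big).
\]
Now $\int g^2(\cL^qh-h)=\sum_{j<q}\int(g\circ F_\ve^j)^2r$. For $j<q$ we have $\|g\circ F_\ve^j\|\le C\|g\|$ and, since the
matrix (\ref{4.3}) is bounded, $N(g\circ F_\ve^j)\le CN(g)$. Also $\delta^2=o(\ve^2)$. So, if we fix $\theta'\in(\theta,1)$ and
put $\cE(v)=\theta'N(v)+K\|v\|^2$, then (\ref{4.2}) gives
\begin{equation}\label{6.2}
\cE(P^qv)\le\cE(v)-(\theta'-\theta)N(v)+o(\ve^2)\|v\|^2.
\end{equation}
With (\ref{5.2}) this yields (\ref{5.3}) for some $\gamma>0$, and Lemma \ref{lem3.2} applies. For the fixed point
$v=\vr_\ve/h$, (\ref{6.2}) gives $N(v)\le o(\ve^2)\|v\|^2$, while $\|v\|^2=1+\|v-1\|^2\le1+C\ve^{-2}N(v)$. Hence
$\|\vr_\ve\|_\ve\le C$, and (\ref{2.6}), (\ref{2.7}) follow.

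If $d=1$ and $\bar B$ has no zeros, we can take $\pi_0=1/|\bar B|$. For a suitable real $\alpha\ne0$ the function
$\phi=\bar B^{-1}\exp(-i\alpha\int_0^x\bar B^{-1})$ is periodic. It satisfies $K_1\phi=i\alpha\phi$, and so it has zero
integral. By (\ref{3.3}), $\|\cL J^\ve\phi-e^{i\alpha\ve}J^\ve\phi\|_{L^1}\le C\ve^2$. Hence
$\|\cL^nJ^\ve\phi\|_{L^1}\ge c-Cn\ve^2$, which shows that the order $\ve^2$ is optimal.
\end{proof}

\subsection{One sink}

\begin{proof}[Proof of Theorem \ref{thm2.3}(ii)]
Let the sink be $x=0$ and $\bar B'(0)=-\beta<0$. Our weight is a Gaussian at the sink plus a small tail which
loses mass under $\cL$. Put
\[
\phi_0=\chi(x)\exp\Big(-\frac{\beta x^2}{\ve A(0)}\Big),\qquad T=(1+V/\ve)^{-p},\qquad
\phi=\phi_0+\eta T,\qquad\eta=\ve^{1/4}.
\]
Here $\chi$ is a smooth cutoff supported near $0$ and equal to $1$ on an interval $I$ around $0$. The function $V$ is
smooth, equal to $x^2$ near $0$, positive elsewhere, and $\bar BV'<0$ away from the zeros of $\bar B$. Since $\bar B'>0$
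at the other zero and $\bar BV'/V\to-2\beta$ at $0$, we can fix $p\ge1$ so large that $-\bar B'+p\bar BV'/V\le-c$ for
$x\ne0$.

We have $|T^{(j)}|\le C_j(\ve+V)^{-j/2}T$, $|\bar B|\le CV^{1/2}$ and $K_1T=(-\bar B'+p\bar BV'/(\ve+V))T$. So
$\cG T\le(-c+C\ve/(\ve+V))T$. As $\phi_0$ is bounded below on each set $\{V\le C\ve\}$, it follows, with new
constants, that
\begin{equation}\label{6.3}
\cG T\le-cT+C\phi_0,\qquad|(\cG T)^{(j)}|\le C_j\ve^{-j/2}T.
\end{equation}
In the variable $\xi=x/\sqrt\ve$ the operator $\cG$ equals $\psi\mapsto\beta(\xi\psi)'+\frac12A(0)\psi''$ plus
$\sqrt\ve$ times an operator whose coefficients and their derivatives grow at most polynomially, uniformly in $\ve$.
The main part annihilates the Gaussian, and the cutoff contributes exponentially small terms. Hence
\begin{equation}\label{6.4}
|\phi_0^{(j)}|\le C_j\ve^{-j/2}T,\qquad|(\cG\phi_0)^{(j)}|\le C_j\ve^{(1-j)/2}T.
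\end{equation}

Take $h=J^\ve\phi$. Then $|h/\rho-\phi|+|\nab(h/\rho)|\le C\sqrt\ve\,T\le C\ve^{1/4}\phi$. Apply (\ref{3.3}) with $k$ so
large that its right hand side, which is $O(\ve^{k/2})$, is at most $\ve^{3/2}\min T$. By (\ref{6.3}) and (\ref{6.4}),
\[
r=\ve\eta\rho\,\cG T+O(\ve^{3/2}T),\qquad|r|+|\nab r|\le C\ve\eta T\le C\ve h.
\]
So $h$ is admissible, $\delta\le C\ve$, and $r\le-c\ve\eta T+C\ve\eta h$. Since $\cL$ is positive and $\cL h\le2h$, the
sum $\cL^qh-h=\sum_{j<q}\cL^jr$ obeys an upper bound of the same form. Thus (\ref{4.2}) gives, for $g=P^qv$,
\begin{equation}\label{6.5}
N(g)+K\|g\|^2+c\ve\int g^2\eta T\,dz\le\theta N(v)+(K+o(\ve))\|v\|^2.
\end{equation}

Suppose that $\int gh\,dz=0$, and let $a$ be the mean of $g$ for the measure $\phi_0\,dz$ on $I\times\bbT^m$. A Gaussian
of variance $O(\ve)$ restricted to an interval satisfies the Poincar\'e inequality with constant $O(\ve)$. So
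\[
\int_{I\times\bbT^m}(g-a)^2\phi_0\,dz\le C\int(\ve|\nabla_xg|^2+|Dg|^2)\phi_0\,dz\le C\ve^{-1}N(g).
\]
Outside $I$ we have $\phi_0\le\eta T$. Therefore
\[
\|g\|^2\le\|g-a\|^2\le C\ve^{-1}N(g)+C\int g^2\eta T\,dz+C\eta a^2\int T\,dz.
\]
As $\int T\le C\sqrt\ve\le C\int_I\phi_0$, the last term is at most $C\eta\|g\|^2$ and can be absorbed on the left.
With $\cE=\theta N+K\|\cdot\|^2$ we then get from (\ref{6.5}) that $(1+c\ve)\cE(P^qv)\le(1+o(\ve))\cE(v)$ whenever
$\int vh\,dz=0$.

Finally, $c\ve^{p+1}\le h\le C$ and $|\nab\log h|\le C$. So $\cE(v)$ and $\|hv\|_\ve^2$ are comparable up to a fixed power
of $\ve$. This proves (\ref{2.12}) for $u$ with zero integral. Lemma \ref{lem3.2} gives the rest, since (\ref{3.1})
applied to the constant function shows that $\|\vr_\ve\|_\ve\le\ve^{-C}$.
\end{proof}

\subsection{Arbitrary averaged flows}
Now take $h=\rho$, which is admissible with $\delta\le C\ve$ by (\ref{3.5}). Proposition \ref{prop4.1} gives
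\begin{equation}\label{6.6}
N(P^qv)+K\|P^qv\|^2\le\theta N(v)+K(1+C\ve)\|v\|^2.
\end{equation}
Since $\|P^nv\|\le C\|v\|$ for $n\le1/\ve$, iteration yields
\begin{equation}\label{6.7}
N(P^nv)\le C\theta^{n/q}N(v)+C\|v\|^2\quad\mbox{for }n\le1/\ve.
\end{equation}

We will show that the support of an invariant density spreads along all pseudo-orbits of the averaged flow. Let
$\Lambda>0$ and an integer $\ell\ge1$ be constants to be chosen. Set
$Q(x_0)=\{x:|x-x_0|_\infty<\ell\ve\}\times\bbT^m$, and let $|Q|$ be the volume of this box. We say that a function $v\ge0$
occupies $x_0$ if there exists $w\in H^1$ vanishing outside $Q(x_0)$ such that
\begin{equation}\label{6.8}
0\le w\le1,\qquad\int w\,dz\ge\tfrac23|Q|,\qquad\int|\nab w|^2dz\le\Lambda|Q|,
\end{equation}
and $w$ is bounded by a constant multiple of $v$. Two functions whose product vanishes cannot occupy the same point.

\begin{lemma}\label{lem6.2}
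The constants $\Lambda$ and $\ell$ can be chosen so that the following holds for all small $\ve$.

(a) If $v$ occupies $x_0$, $n\in\{\ell^2,\ell^2+1\}$ and $|x_1-x_0-\ell^2\ve\bar B(x_0)|\le\ell\ve$, then $P^nv$ occupies $x_1$.

(b) If $v\in H^1$ is nonnegative and nonzero, and $N(v)\le C\ve\|v\|^2$ with a given constant $C$, then $v$ occupies
some point.
\end{lemma}
\begin{proof}
Fix a smooth $\chi_0:\bbR^d\to[0,1]$ supported in $(-1,1)^d$ with mean at least $5/6$ over this cube. Let
$\chi_{x'}(x)=\chi_0((x-x')/\ell\ve)$, so that $|\nab\chi_{x'}|\le\|\nabla\chi_0\|_{L^\infty}$.

(a) Let $w$ be as in the definition, and use the coordinates $X=(x-x_0)/\ve$, in which $|Q|=(2\ell)^d$. For $X$ in the
box around $x_1$ and $X'$ in the box around $x_0$ we have $|X-X'-n\bar B(x_0)|\le C\ell$, so that
$\mathfrak g_{x_0,n}(X-X')\ge c\ell^{-d}$. Hence $\mathfrak g_{x_0,n}*\bar w\ge2c_1$ on $Q(x_1)$, where $c_1>0$ does not
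depend on $\ell$ or $\Lambda$. Set
\[
w'=\chi_{x_1}\min(1,P^nw/c_1).
\]
This function is bounded by a multiple of $P^nv$. By (\ref{6.7}),
\[
\int|\nab w'|^2\le C_3(\theta^{n/q}\Lambda+1)|Q|,
\]
where $C_3\ge2\|\nabla\chi_0\|^2_{L^\infty}$ does not depend on $\ell$ or $\Lambda$. We take $\Lambda=2C_3$. Then $w'$
satisfies the last condition in (\ref{6.8}) once $\ell$ is large.

For fixed $\ell$ and $\ve\to0$ the map $F_\ve$, written in the coordinates $(X,y)$, converges in $C^1$ on bounded sets to
the frozen map of Lemma \ref{lem3.5}, uniformly in $x_0$. In these coordinates the functions $w$ in question form a fixed
compact subset of $L^2$, and the operators are uniformly bounded in $L^2$. So $\|P^nw-\hat P^n_{x_0}w\|_{L^2}\to0$
uniformly in $x_0$ and $w$. By Lemma \ref{lem3.5} and Chebyshev's inequality, $P^nw\ge c_1$ on $Q(x_1)$ outside a set of
volume at most
\[
c_1^{-2}\big(\beta_n^2(1+\Lambda)+o(1)\big)|Q|.
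\]
This is at most $|Q|/6$ if $\ell$ is large and then $\ve$ is small. Hence $\int w'\ge\frac23|Q|$.

(b) Averaging over $x_0$ we find a box $Q=Q(x_0)$ with $\int_Q|\nab v|^2<C\ve\int_Qv^2$. Normalize $v$ so that
$\int_Qv^2=|Q|$. As $\ell$ is fixed and $v\ge0$, the Poincar\'e inequality on $Q$ gives $\int_Q(v-1)^2=o(1)|Q|$. So
$w=\chi_{x_0}\min(1,v)$ satisfies (\ref{6.8}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.4}]
Fix a small $\ve$. By the compactness of the embedding $H^1\subset L^2$, for every $\alpha>0$ we have
$\|v\|^2\le\alpha N(v)+C_{\alpha,\ve}\|\rho v\|_{L^1}^2$. So (\ref{6.6}) gives the Lasota--Yorke inequality
\[
N(P^qv)\le\theta'N(v)+C_\ve\|\rho v\|_{L^1}^2,\qquad\theta'<1.
\]
As $\cL$ contracts $L^1$, it is power bounded and quasi-compact on $H^1$ by the Ionescu Tulcea--Marinescu theorem (see
\cite{HH}). Also the iterates of every smooth probability density eventually stay in one closed ball of $H^1$. This
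ball is compact in $L^1$, and by approximation it attracts all probability densities in $L^1$. For a Markov operator
with such a compact attracting set, the spectral decomposition theorem (Theorem 5.3.1 in \cite{LM}) provides
probability densities $g_1,\dots,g_k$ with disjoint supports, permuted by $\cL$, and linear functionals $l_i$ such that
\begin{equation}\label{6.9}
\Big\|\cL^n\Big(u-\sum_{i=1}^kl_i(u)g_i\Big)\Big\|_{L^1}\to0\quad\mbox{for all }u\in L^1.
\end{equation}
Being periodic, the $g_i$ belong to the attracting ball, and so to $H^1$.

Let $v_i=g_i/\rho$. Summing (\ref{6.6}) over a cycle of the permutation we find in it an element with
$N(v_i)\le C\ve\|v_i\|^2$. By Lemma \ref{lem6.2} it occupies some point, and then $P^{\ell^2}v_i$ and $P^{\ell^2+1}v_i$
occupy a common point. So they coincide, and the cycle has length one. Thus $\cL g_i=g_i$ for all $i$.

By (\ref{6.9}) the sequence $\cL^nu$ now converges in $L^1$ for every $u$. So $1$ is the only eigenvalue on the unit
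circle, and by quasi-compactness the convergence is exponential in $H^1$. For $u=\phi g_i$ with $\phi\in C^1$ the limit is
dominated by a multiple of $g_i$, and so it equals $g_i\int\phi g_i$. Hence each measure $g_idz$ is exponentially mixing.
As in Lemma \ref{lem3.2}, the union of their basins has full Lebesgue measure. So these are all the physical measures
and $k_\ve=k$.

Let $Z_i$ be the set of points occupied by $v_i$. These sets are nonempty and disjoint. We claim that for some $\eta>0$
independent of $\ve$ the open $\eta$-neighborhood $U_i$ of $\varphi^1(Z_i)$ is contained in $Z_i$. Indeed, let $x\in Z_i$
and $|x'-\varphi^1(x)|<\eta$. Let $t_1$ be the least multiple of $\ell^2\ve$ with $t_1\ge1$, and join $x$ to $x'$ by the path
\[
\xi(t)=\varphi^t(x)+\frac t{t_1}\big(x'-\varphi^{t_1}(x)\big),\qquad0\le t\le t_1.
\]
Then $|\dot\xi-\bar B(\xi)|\le C(\eta+\ell^2\ve)$. So the points $\xi_j=\xi(j\ell^2\ve)$ satisfy
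\[
|\xi_{j+1}-\xi_j-\ell^2\ve\bar B(\xi_j)|\le C\ell^2\ve(\eta+\ell^2\ve)\le\ell\ve
\]
if $\eta=(2C\ell)^{-1}$ and $\ve$ is small. By Lemma \ref{lem6.2}(a) they all lie in $Z_i$, which proves the claim.

Consequently, $\varphi^1(\overline{U_i})\subset\overline{\varphi^1(Z_i)}\subset U_i$, so that $U_1,\dots,U_k$ are pairwise
disjoint trapping regions. Each contains a ball of radius $\eta$, and so $k\le C\eta^{-d}$.
\end{proof}

\end{document}
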